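\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{propB}{Proposition B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varepsilon}

\begin{document}

\title{Banach spaces all of whose subspaces have greedy bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46B15, 46C15; Secondary 46B03, 41A65}
\keywords{Greedy bases; unconditional bases; characterizations of Hilbert space}

\begin{abstract}
We prove that a Banach space is isomorphic to $\ell_2$ if each of its infinite dimensional closed subspaces has a greedy basis. The same conclusion holds if all its subspaces and all its quotients have unconditional bases, and also if it has type $2$ and all its subspaces have unconditional bases. In addition, we show that every $1$-greedy basis is bidemocratic.
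\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a real Banach space with a normalized Schauder basis $(e_i)$. We identify $x=\sum x_ie_i$ with its sequence of coefficients, write $(\tilde x_n)$ for the nonincreasing rearrangement of $(|x_i|)$, and put $\one_A=\sum_{i\in A}e_i$. Let $G_n(x)$ be obtained from $x$ by keeping $n$ coefficients of largest modulus, and let $\sigma_n(x)$ be the distance from $x$ to the vectors with at most $n$ nonzero coefficients. The basis is \emph{$C$-greedy} if
$$\|x-G_n(x)\|\le C\sigma_n(x)\qquad(x\in X,\ n\in\N),$$
and \emph{greedy} if this holds for some $C$. It is \emph{$\Delta$-democratic} if $\|\one_A\|\le\Delta\|\one_B\|$ whenever $|A|\le|B|$. Its \emph{fundamental function} is $\varphi(n)=\sup_{|A|\le n}\|\one_A\|$. Konyagin and Temlyakov proved the following.

\begin{thmA}{\rm\cite{KoT}} A normalized basis is greedy if and only if it is unconditional and democratic.
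\end{thmA}

Whether a given space has a greedy basis can be hard to see. Dilworth, Freeman, Odell and Schlumprecht \cite{DFOS} constructed one in the Besov space $(\oplus_n\ell_p^n)_{\ell_q}$, $1<q<\infty$, whose natural basis is not democratic for $p\ne q$. Schechtman \cite{Sch} showed that $\ell_q(\ell_p)$ has none for $p\neq q$. Here we determine the spaces in which greedy bases exist hereditarily. Unless they are called finite dimensional, subspaces and quotients are infinite dimensional, and subspaces are closed.

For Schauder bases the hereditary property does not single out $\ell_2$. Although Szankowski \cite{Sz} showed that it forces type $2-\vp$ and cotype $2+\vp$ for every $\vp>0$, Johnson \cite{J} found a non-Hilbertian space in which every subspace of every quotient has a basis (see also \cite{JS}). For unconditional bases the corresponding question is an old problem. Suppose that every subspace of $X$ has an unconditional basis. Then $X$ has weak cotype $2$ by the work of Figiel and Johnson \cite{FJ}, and $X$ contains $\ell_2$ by a theorem of Komorowski and Tomczak-Jaegermann \cite{KT1}. The latter authors also proved that $X$ is Hilbertian if the hypothesis is imposed on the larger space $\ell_2(X)$ \cite{KT2}. These results do not cover the sums $(\oplus_nE_n)_{\ell_2}$ in which the finite dimensional spaces $E_n$ move away from Euclidean spaces very slowly.

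Our main result needs no hypothesis on $\ell_2(X)$.

\begin{thm}\label{T:1}
For an infinite dimensional Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[a)] $X$ is isomorphic to $\ell_2$.
\item[b)] Every subspace of $X$ has a greedy basis.
\item[c)] Every subspace and every quotient of $X$ has an unconditional basis.
\item[d)] $X$ has type $2$ and every subspace of $X$ has an unconditional basis.
\end{enumerate}
\end{thm}

To our knowledge none of (b), (c), (d) was known to imply (a). Normalized unconditional basic sequences in weak Hilbert spaces are democratic \cite{Pi}. It therefore follows that \emph{every separable non-Hilbertian weak Hilbert space has a subspace without an unconditional basis}.

In (b) one cannot replace greedy bases by the almost greedy bases considered in \cite{DKK}. Indeed, every subspace of Edgington's $2$-convex weak Hilbert space \cite{Ed} has a basis \cite{NT} and contains $\ell_2$, complemented by Maurey's extension theorem. Hence it has an almost greedy basis \cite{DKK}.

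Theorem~\ref{T:1} comes from a local statement. For a finite dimensional space $Y$, let $\chi(Y)$ be the infimum of $\|A\|\|B\|$ over all factorizations $BA=\mathrm{id}_Y$ through a space with a $1$-unconditional basis. We say that $X$ has \emph{property} (L) if $\chi$ is bounded on the finite dimensional subspaces of $X$. This is the case if every subspace of $X$ has an unconditional basis (Lemma~\ref{L:local}).

\begin{thm}\label{T:2}
Let $X$ be an infinite dimensional Banach space with property {\rm(L)}. Then $X$ has nontrivial type, and the following hold.
\begin{enumerate}
\item[a)] Every normalized unconditional basis of $X$ dominates the unit vector basis of $\ell_2$.
\item[b)] Every greedy basis of $X$ is symmetric. More precisely, the norm of $X$ is equivalent to
$$\Big(\sum_{j\ge0}\varphi(2^j)^2\,\tilde x_{2^j}^{\,2}\Big)^{1/2}.$$
\end{enumerate}
\end{thm}

To bound $\chi$ from below we place three norms on the same coordinates and test them on three families of vectors. Arguments of this kind originate in \cite{JLS,Ke,Bo}, and the use of nested partitions is due to Komorowski and Tomczak-Jaegermann \cite{KT1,KT2}. There are two new ingredients. First, our criterion involves only averages over signs, so the Hilbert spaces supplied by $\ell_2(X)$ in \cite{KT2} can be replaced by systems built from Hadamard matrices. Second, after ordering the coordinates by size, the system needed for one block of a vector can be fitted under a later block of that same vector.

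The paper \cite{DFOS} also studies $1$-greedy bases. Albiac and Wojtaszczyk \cite{AW} asked about renormings which make a greedy basis $1$-greedy. Such a renorming need not exist \cite{DOSZ}. Marcos and Ansorena \cite{MA} recently proved that it does exist if the basis is \emph{bidemocratic}, that is, if $\sup_n\varphi(n)\varphi^*(n)/n<\infty$, where $\varphi^*$ is the fundamental function of the biorthogonal sequence. We add the converse, by a short argument independent of the rest of the paper.

\begin{thm}\label{T:3}
A greedy basis is $1$-greedy for some equivalent norm if and only if it is bidemocratic.
\end{thm}

We have not been able to remove the type $2$ assumption from Theorem~\ref{T:1}(d). Theorem~\ref{T:2} points to a test case.

\begin{prob}
Does every subspace of the Lorentz space in Theorem~\ref{T:2}(b), with $\varphi(n)=\sqrt{n\log_2(n+1)}$, have an unconditional basis?
\end{prob}

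\section{Proof of Theorems \ref{T:1}, \ref{T:2} and \ref{T:3}}

Products, moduli and inequalities of vectors are understood coordinatewise. For the standard facts on bases, type, cotype and finite representability we refer to \cite{LT,MS}.

\begin{lem}\label{L:local}
Let $X$ be infinite dimensional. If every subspace of $X$ has an unconditional basis, then $X$ has {\rm(L)}. If $X$ has {\rm(L)}, then so do $X\oplus\ell_2$ and every space which is crudely finitely representable in $X$.
\end{lem}

\begin{proof}
Let $X_0\subset X$ have codimension $d$. Every finite dimensional $Y\subset X$ is the direct sum of $Y\cap X_0$ and a space of dimension at most $d$, with projections bounded in terms of $d$. Thus, if (L) fails in $X$, it fails in every subspace of finite codimension. Mazur's construction then produces spaces $Y_n\subset X$ with $\chi(Y_n)>n$ which form a finite dimensional decomposition of their closed span. The $Y_n$ are uniformly complemented in that span, which therefore has no unconditional basis.

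Since $\chi(Y)\le d(Y,Y')\chi(Y')$, property (L) passes to crudely finitely representable spaces. Given a finite dimensional $F\subset X$, choose $X_0$ of finite codimension with $\|x\|\le2\|x+x_0\|$ for $x\in F$ and $x_0\in X_0$. Dvoretzky's theorem in $X_0$ shows that $F\oplus\ell_2^n$ embeds into $X$ with a universal constant. So $X\oplus\ell_2$ is crudely finitely representable in $X$.
\end{proof}

The main work lies in the next two lemmas. In both of them, $E$ is an infinite dimensional space with a normalized $1$-unconditional basis, nontrivial type and property (L).

\begin{lem}\label{L:lower}
There is $C<\infty$ such that $(\sum\|x_k\|^2)^{1/2}\le C\|\sum x_k\|$ for every finite family of disjointly supported vectors $x_k\in E$.
\end{lem}

\begin{lem}\label{L:upper}
If the basis of $E$ is democratic, then there is $C<\infty$ such that
$$\Big\|\sum_{j=0}^Nc_j\one_{A_j}\Big\|\le C\Big(\sum_{j=0}^Nc_j^2\,\varphi(2^j)^2\Big)^{1/2}$$
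for all $N$, all scalars $c_j$, and all pairwise disjoint sets $A_j$ with $|A_j|=2^j$.
\end{lem}

We first deduce Theorems \ref{T:2} and \ref{T:1} from them.

\begin{proof}[Proof of Theorem \ref{T:2}]
Suppose that $X$ has no nontrivial type. Then $\ell_1$, and hence $L_1$ and $\ell_{3/2}$, are finitely representable in $X$. So $\ell_{3/2}$ has (L). Lemma~\ref{L:upper} for $E=\ell_{3/2}$ and $c_j=1/\varphi(2^j)$ gives $(N+1)^{2/3}\le C(N+1)^{1/2}$ for all $N$, which is false.

After renorming we may assume that the given basis is $1$-unconditional. Part (a) is contained in Lemma~\ref{L:lower}. For (b), let $x$ be finitely supported. Rank the coordinates by decreasing $|x_i|$, and let $A_j$ consist of those of ranks $2^j,\dots,2^{j+1}-1$. Then
$$\sum_j\tilde x_{2^{j+1}}\one_{A_j}\le|x|\le\sum_j\tilde x_{2^j}\one_{A_j}.$$
The upper estimate follows from Lemma~\ref{L:upper}. The lower estimate follows from Lemma~\ref{L:lower}, democracy, and the inequalities $\varphi(2^{j+1})\le2\varphi(2^j)$ and $\tilde x_1\le\|x\|$.
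\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Clearly (a) implies the other conditions. Under any one of these, $X$ has (L) and a normalized unconditional basis $(e_i)$, which we may assume to be $1$-unconditional. By Theorem~\ref{T:2}, $X$ has nontrivial type and $(e_i)$ dominates the unit vector basis of $\ell_2$. By James' theorem $X$ is reflexive.

If (d) holds, type $2$ gives the reverse domination. If (c) holds, then each subspace of $X^*$ is the dual of a quotient of $X$, and so has an unconditional basis. Theorem~\ref{T:2}(a) applied to $X^*$ again gives the reverse domination. In both cases $X$ is isomorphic to $\ell_2$.

Assume (b), and take $(e_i)$ to be greedy and $\Delta$-democratic. By Theorem~\ref{T:2}, a space with (L) is isomorphic to $\ell_2$ as soon as it has a greedy basis whose fundamental function is $O(\sqrt n)$. Suppose, for a contradiction, that $X$ is not isomorphic to $\ell_2$. Then we can choose integers $0\le p_1<p_2<\cdots$ such that
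$$\varphi(2^{p_{r+1}})\ge r\sqrt{m_r}\,\varphi(2^{p_r}),\qquad\text{where }m_r=2^{p_{r+1}-p_r}.$$
Let $F_r$ be spanned by the indicators of $m_r$ sets of size $2^{p_r}$, where all the sets, for all $r$, are pairwise disjoint. Let $Y$ be the closed span of the $F_r$. Every signed sum of the $m_r$ normalized indicators spanning $F_r$ has norm at least $r\sqrt{m_r}/\Delta$. Hence $Y$ is not isomorphic to $\ell_2$.

We claim that $Y$ is isomorphic to $(\oplus_rF_r)_{\ell_2}$. The lower estimate is Lemma~\ref{L:lower}. For the upper estimate let $y_r\in F_r$, and rank the $2^{p_{r+1}}$ coordinates underlying $F_r$ by decreasing $|y_r|$. Let $A_r'$ consist of the first $2^{p_r}$ of them, on which $|y_r|$ is constant. For $p_r\le j<p_{r+1}$, let $A_j$ consist of those of ranks $2^j+1,\dots,2^{j+1}$. Then
$$|y_r|\le(\tilde y_r)_{2^{p_r}}\one_{A_r'}+\sum_{p_r\le j<p_{r+1}}(\tilde y_r)_{2^j}\one_{A_j}.$$
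Apply Lemma~\ref{L:upper} to each of the families $(A_r')$ and $(A_j)$, and then Theorem~\ref{T:2}(b) to each $y_r$. This gives $\|\sum y_r\|^2\le C'\sum\|y_r\|^2$ and proves the claim.

By assumption $Y$ has a greedy basis, and by reflexivity this basis is weakly null. By the claim it has a subsequence equivalent to the unit vector basis of $\ell_2$. Its fundamental function is therefore $O(\sqrt n)$, by democracy. Thus $Y$ is isomorphic to $\ell_2$, a contradiction.
\end{proof}

We now prepare the proofs of Lemmas \ref{L:lower} and \ref{L:upper}. Let $S$ be a finite set and let $\theta=(\theta_k)_{k\in S}$ be independent random signs. For a norm $N$ on $\R^S$ with dual norm $N^*$, put
$$\bar N(a)=\E N(\theta a),\qquad\bar N^*(b)=\E N^*(\theta b).$$
The norms in the next lemma need not be unconditional.

\begin{lem}\label{L:three}
Let $N_1,N_2,N_3$ be norms on $\R^S$, and equip
$$Y=\{(z_1,z_2,z_3)\in(\R^S)^3: z_1+z_2+z_3=0\}$$
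with the norm $\max_sN_s(z_s)$. If $\Lambda>6\chi(Y)$, then $S$ can be partitioned into three possibly empty sets $S_1,S_2,S_3$ such that
\begin{equation}\label{E:three}
\sum_{k\in S_s}|a_kb_k|\le\Lambda\,\bar N_s^*(b)\,\max_{r\ne s}\bar N_r(a)\qquad(a,b\in\R^S,\ s=1,2,3).
\end{equation}
\end{lem}

\begin{proof}
Choose a space $W$ with a $1$-unconditional basis $(w_j)$, and operators $A:Y\to W$ and $B:W\to Y$ with $BA=\mathrm{id}_Y$ and $\|A\|\|B\|\le\Lambda/6$. For $y\in Y$ and $y^*\in Y^*$ put
$$\beta(y,y^*)=\sum_j|w_j^*(Ay)|\,|y^*(Bw_j)|.$$
Then $\beta(y,y^*)\le(\Lambda/6)\|y\|\|y^*\|$. Let $\theta'$ be an independent copy of $\theta$. The Cauchy--Schwarz inequality and Khintchine's inequality (with constant $\sqrt2$), applied for each $j$, give
\begin{equation}\label{E:beta}
\sum_k\beta(y_k,y_k^*)\le2\,\E\beta\Big(\sum_k\theta_ky_k,\sum_k\theta_k'y_k^*\Big)
\le\frac\Lambda3\,\E\Big\|\sum_k\theta_ky_k\Big\|\;\E\Big\|\sum_k\theta_ky_k^*\Big\|.
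\end{equation}

For $k\in S$ let
$$\xi_{1,k}=(0,e_k,-e_k),\qquad\xi_{2,k}=(-e_k,0,e_k),\qquad\xi_{3,k}=(e_k,-e_k,0),$$
and let $\pi_{s,k}\in Y^*$ be the $k$th coordinate of $z_s$. Fix $k$ and $j$, and put $c_s=w_j^*(A\xi_{s,k})$, $d_s=\pi_{s,k}(Bw_j)$ and $t_s=c_sd_s$. Since $c_1+c_2+c_3=d_1+d_2+d_3=0$, we have
$$(c_3d_1-c_1d_3)^2=(t_2-t_1-t_3)^2-4t_1t_3=\sum_st_s^2-2\sum_{r<s}t_rt_s\le\Big(\sum_s|t_s|\Big)^2.$$
The sum of $c_3d_1-c_1d_3$ over $j$ equals $\pi_{1,k}(\xi_{3,k})-\pi_{3,k}(\xi_{1,k})=2$. Hence $\sum_s\beta(\xi_{s,k},\pi_{s,k})\ge2$. We assign $k$ to a set $S_s$ for which $\beta(\xi_{s,k},\pi_{s,k})\ge2/3$.

Now fix $s$, and use \eqref{E:beta} with $y_k=a_k\xi_{s,k}$ and $y_k^*=b_k\pi_{s,k}$. The left side is at least $\frac23\sum_{k\in S_s}|a_kb_k|$. The two expectations on the right are at most $2\max_{r\ne s}\bar N_r(a)$ and $\bar N_s^*(b)$, respectively. This gives \eqref{E:three}.
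\end{proof}

\begin{lem}\label{L:had}
Let $u,u^*$ be finitely supported nonnegative sequences, let $\gamma>0$ and $n\in\N$. Suppose that $\sum_iu_iu_i^*\ge\gamma$ and that $u_iu_i^*\le\gamma/(4n)$ for all $i$. Then there is a biorthogonal system $(g_k,g_k^*)_{k=1}^n$ with
$$|g_k|\le u\quad\text{and}\quad|g_k^*|\le2u^*/\gamma\qquad(1\le k\le n).$$
\end{lem}

\begin{proof}
Let $d$ be the power of $2$ with $n\le d<2n$. Every product $u_iu_i^*$ is less than $\gamma/(2d)$. Collecting indices one at a time, we find disjoint sets $J_1,\dots,J_d$ such that each sum $\nu_l=\sum_{i\in J_l}u_iu_i^*$ lies in $[\gamma/(2d),\gamma/d)$. Let $(H_{kl})$ be a $d\times d$ matrix with entries $\pm1$ and orthogonal rows, and take
$$g_k=\sum_{l=1}^dH_{kl}\,u\one_{J_l},\qquad g_k^*=\sum_{l=1}^d\frac{H_{kl}}{d\nu_l}\,u^*\one_{J_l}.\qedhere$$
\end{proof}

We rely on two classical results.

\begin{propB}
Let $F$ be a space with a $1$-unconditional basis.
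\begin{enumerate}
\item[i)] {\rm(Maurey; see \cite[Vol.~II, Theorem 1.d.6 and Section 1.f]{LT})} If $F$ has cotype $q<\infty$, then
$$\E\Big\|\sum_k\theta_ky_k\Big\|\le M\Big\|\Big(\sum_ky_k^2\Big)^{1/2}\Big\|\qquad(y_k\in F),$$
where $M$ depends only on $q$ and the cotype constant.
\item[ii)] {\rm(Lozanovskii \cite{Lo})} If $F$ is finite dimensional, then every probability vector is a product $vv^*$, where $v\in F$ and $v^*\in F^*$ are nonnegative, have norm one, and have the same support.
\end{enumerate}
\end{propB}

Since $E$ has nontrivial type, one constant $M\ge1$ works in (i) for $E$, for all spans $F$ of disjointly supported vectors in $E$, and for their duals $F^*$. By Lemma~\ref{L:local} we can also fix $\Lambda\ge1$ such that $6\chi(Y)<\Lambda$ whenever $Y$ is finite dimensional and $2$-isomorphic to a subspace of $E\oplus_\infty\ell_2$.

Both proofs below use norms of the form
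\begin{equation}\label{E:norms}
N_1(z)=\Big\|\sum_{k\in S}z_kv_k\Big\|,\qquad N_2(z)=h\Big\|\sum_{k\in S}z_kg_k\Big\|,\qquad N_3(z)=h^2\|z\|_{\ell_2}.
\end{equation}
Here $h>0$, the $v_k\in E$ are normalized and disjointly supported, and $(g_k,g_k^*)$ is a biorthogonal system in which each $g_k$ lies in the unit ball of $E$ and is disjoint from all the $v_l$. The map
$$(z_1,z_2,z_3)\mapsto\Big(\sum_kz_{1,k}v_k+h\sum_kz_{2,k}g_k,\ h^2z_3\Big)$$
is a $2$-isomorphic embedding of the space $Y$ of Lemma~\ref{L:three} into $E\oplus_\infty\ell_2$. So \eqref{E:three} holds with our fixed $\Lambda$. Note also that $N_2^*(b)\le h^{-1}\|\sum b_kg_k^*\|$ by biorthogonality.

\begin{proof}[Proof of Lemma \ref{L:lower}]
Let $F$ be the span of normalized, disjointly supported vectors $v_1,\dots,v_N\in E$. We use coordinates with respect to $(v_k)$. Let $a\in F$ satisfy $\|a\|_{\ell_2}=1$, and put $\vp=\|a\|$. We have to bound $\vp$ from below by a constant depending only on $E$. We may assume that $a_1\ge\dots\ge a_N>0$. Put
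$$\mu(A)=\sum_{k\in A}a_k^2,\qquad h=\frac1{8M\Lambda},\qquad\delta=\frac{h^2}{12}.$$
We may also assume that $\vp\le\delta/6$.

Call a nonempty interval $I\subset\{1,\dots,N\}$ \emph{thin} if it has a subset $I'$ with
$$\mu(I')\ge\mu(I)/2\quad\text{and}\quad\|a\one_{I'}\|\le\delta\mu(I)^{1/2}.$$
Since $\|a\one_{I'}\|^2\ge\mu(I')/|I|$, a thin interval has at least $1/(2\delta^2)\ge32$ points. An interval $J$ which is not thin satisfies $\delta\mu(J)^{1/2}<\|a\one_J\|\le\vp$, so that $\mu(J)\le\vp^2/\delta^2$.

Starting from $\{1,\dots,N\}$, cut off the shortest thin initial segment of what remains, as long as there is one. Call the resulting intervals \emph{blocks}. What is left at the end has measure at most $\vp^2/\delta^2$. If we delete the last point of a block, we obtain an interval which is not thin and which carries at least half of the measure of the block, because $a$ is nonincreasing. So each block has measure at most $2\vp^2/\delta^2$.

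Sort the blocks into classes according to the interval $(2^{-s-1},2^{-s}]$ containing their measure. Within each class, group consecutive blocks into disjoint pairs $(I,\hat I)$, with $I$ to the left of $\hat I$. At most one block in each class is left over. Summing a geometric series, we see that these blocks have total measure at most $8\vp^2/\delta^2$. Thus the pairs carry measure at least $1-9\vp^2/\delta^2\ge3/4$. As $\mu(\hat I)\le2\mu(I)$, their first members carry measure at least $1/4$.

Fix a pair $(I,\hat I)$ and let $n=\lfloor|I|/32\rfloor\ge|I|/64$. Let $T_I$ consist of the first $\min(n,|I'|)$ points of $I'$. Then $\mu(T_I)\ge\mu(I)/128$, and therefore
\begin{equation}\label{E:source}
\|a\one_{T_I}\|\le12\delta\mu(T_I)^{1/2}=h^2\mu(T_I)^{1/2}.
\end{equation}
Let $J$ be $\hat I$ without its last point. Then $J$ is not thin and $\mu(J)\ge\mu(I)/4$. By Proposition~B(ii), we can write $a^2\one_J/\mu(J)=w\,u_I^*$ with nonnegative norm one vectors $w\in F$ and $u_I^*\in F^*$ supported on $J$. The set
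$$J'=\big\{k\in J: a_k<\delta\mu(J)^{1/2}w_k\big\}$$
satisfies $\|a\one_{J'}\|\le\delta\mu(J)^{1/2}$, and hence $\mu(J')<\mu(J)/2$. For $u_I=w\one_{J\setminus J'}$ we thus have $\|u_I\|\le1$, $u_I^*(u_I)\ge1/2$, and
\begin{equation}\label{E:host}
\mu(T_I)^{1/2}u_I\le\frac{\mu(I)^{1/2}}{\delta\mu(J)^{1/2}}\,a\one_J\le\frac2\delta\,a\one_{\hat I}.
\end{equation}
Since $J$ lies to the right of $I$, we have $a_k^2\le\mu(I)/|I|$ for $k\in J$. So all coordinates of $u_Iu_I^*$ are at most $4/|I|\le1/(8n)$. Lemma~\ref{L:had} with $\gamma=1/2$ gives a biorthogonal system $(g_k,g_k^*)_{k\in T_I}$ in $F\times F^*$ with $|g_k|\le u_I$ and $|g_k^*|\le4u_I^*$.

Let $S$ be the union of the sets $T_I$, so that $\mu(S)\ge2^{-9}$. Consider the norms \eqref{E:norms} and the partition of $S$ given by Lemma~\ref{L:three}. We apply \eqref{E:three} three times, each time with two equal vectors.

\emph{Single coordinates.} If $k\in S_1$, the $k$th unit vector gives $1\le\Lambda\max(h,h^2)<1$. So $S_1$ is empty.

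\emph{Blocks.} Proposition~B(i) in $F^*$ gives $\bar N_2^*(a\one_{T_I})\le4Mh^{-1}\mu(T_I)^{1/2}$. By \eqref{E:source}, both $\bar N_1(a\one_{T_I})$ and $\bar N_3(a\one_{T_I})$ are at most $h^2\mu(T_I)^{1/2}$. Hence
$$\mu(S_2\cap T_I)\le4M\Lambda h\,\mu(T_I)=\mu(T_I)/2.$$
It follows that $\mu(S_3)\ge2^{-10}$.

\emph{The whole vector.} We have $\bar N_3^*(a\one_S)\le h^{-2}$ and $\bar N_1(a\one_S)\le\vp$. By Proposition~B(i) in $F$ and \eqref{E:host},
$$\bar N_2(a\one_S)\le hM\Big\|\sum_I\mu(T_I)^{1/2}u_I\Big\|\le2hM\vp/\delta.$$
Therefore $2^{-10}\le\Lambda h^{-2}\max(1,2hM/\delta)\,\vp$. This is the required lower bound for $\vp$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:upper}]
Let the basis be $\Delta$-democratic, and put $v_j=\one_{A_j}/\|\one_{A_j}\|$. For $I\subset\{0,\dots,N\}$ let $D(I)$ be the norm of the map $c\mapsto\sum_{j\in I}c_jv_j$ from $\ell_2^I$ into $E$. It is enough to bound $D(\{0,\dots,N\})$ by a constant depending only on $E$.

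This time let $h=16M\Lambda$. Adding a point to $I$ increases $D(I)$ by at most $1$. So we can split $\{0,\dots,N\}$ into successive intervals $I_1,\dots,I_m$ with
$$D(I_i)\le h^3+1\quad(i\le m),\qquad D(I_i)\ge h^3\quad(i<m).$$
Let $E_i=\operatorname{span}\{v_j:j\in I_i\}$ and $\Omega_i=\bigcup_{j\in I_i}A_j$, and put
$$t=\max\Big\{\Big\|\sum_{i=1}^my_i\Big\|: y_i\in E_i,\ \sum_{i=1}^m\|y_i\|^2\le1\Big\}.$$
Then $D(\{0,\dots,N\})\le(h^3+1)t$, and it remains to bound $t$. We may assume $t>1$.

Choose $y_i\ge0$ attaining the maximum, and let $b_i=\|y_i\|$. Taking for $P$ either the even or the odd elements of $\{2,\dots,m\}$, we can arrange that $y=\sum_{i\in P}y_i$ has norm at least $(t-1)/2$. Let $y^*\ge0$ be a norm one functional with $y^*(y)=\|y\|$. Define a measure on $\N$ by $\nu(A)=y^*(y\one_A)$.

We first discard the large atoms of $\nu$. For $j\ge1$ let
$$B_j=\big\{k\in A_j:\nu(\{k\})>\nu(A_j)/(8j)\big\},$$
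so that $|B_j|\le8j$. If $B_j$ is nonempty, then $A_j$ contains at least $2^{j-1}/|B_j|$ disjoint sets of size $|B_j|$. Moreover, $y\one_{A_j}$ is a multiple of $v_j$ of norm at most $1$. Democracy and Lemma~\ref{L:lower}, with its constant $C$, give
$$\nu(B_j)\le\frac{\|\one_{B_j}\|}{\|\one_{A_j}\|}\le C\Delta\,(16j2^{-j})^{1/2}.$$
Hence $B=\bigcup_jB_j$ satisfies $\nu(B)\le C_1$, where $C_1$ depends only on $E$. Put $\nu_i=\nu(\Omega_i)$ and
$$Q=\{i\in P:\nu(\Omega_i\setminus B)>\nu_i/2\}.$$
For $i\in P\setminus Q$ we have $\nu_i\le2\nu(\Omega_i\cap B)$. Therefore
\begin{equation}\label{E:mass}
\sum_{i\in Q}\nu_i\ge\frac{t-1}2-2C_1.
\end{equation}
If $Q$ is empty, this bounds $t$. So assume that it is not.

Let $i\in Q$. Then $\nu_i$ and $b_i$ are positive. Put
$$u=\frac{y_i\one_{\Omega_i\setminus B}}{b_i},\qquad u^*=y^*\one_{\Omega_i},\qquad\gamma=\frac{\nu_i}{2b_i},\qquad n=|I_{i-1}|.$$
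We have $u^*(u)\ge\gamma$. Every $j\in I_i$ satisfies $j\ge n$, so all coordinates of $uu^*$ are at most $\nu_i/(8nb_i)=\gamma/(4n)$. Lemma~\ref{L:had} gives a biorthogonal system $(g_k,g_k^*)_{k\in I_{i-1}}$ with
\begin{equation}\label{E:g}
|g_k|\le y_i/b_i,\qquad|g_k^*|\le4(b_i/\nu_i)\,y^*\one_{\Omega_i}.
\end{equation}
Let $S=\bigcup_{i\in Q}I_{i-1}$. As the elements of $Q$ have the same parity, the $g_k$ are disjoint from the vectors $v_l$, $l\in S$. We again consider the norms \eqref{E:norms} and the partition of $S$ given by Lemma~\ref{L:three}.

\emph{Single coordinates.} If $k\in S_3$, then \eqref{E:three} gives $1\le\Lambda h^{-2}\max(1,h)<1$. So $S_3$ is empty.

\emph{Blocks.} Let $i\in Q$. By duality there is $c\in\R^S$, supported on $I_{i-1}$, with $N_1^*(c)=1$ and $\|c\|_{\ell_2}=D(I_{i-1})\ge h^3$. Since $N_1$ is $1$-unconditional, $\bar N_1^*(c)=1$. Proposition~B(i) and \eqref{E:g} give $\bar N_2(c)\le hM\|c\|_{\ell_2}\le h^2\|c\|_{\ell_2}$. If $I_{i-1}$ were contained in $S_1$, then \eqref{E:three} would give $\|c\|_{\ell_2}^2\le\Lambda h^2\|c\|_{\ell_2}$, and so $h\le\Lambda$. This is false, so we can pick $k_i\in I_{i-1}\cap S_2$.

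\emph{One coordinate from each block.} Let $a,a'\in\R^S$ have the entries $b_i$ and $\nu_i/b_i$, respectively, at $k_i$ for $i\in Q$, and let them vanish elsewhere. The definition of $t$ gives $\bar N_1(a)\le t$, and clearly $\bar N_3(a)\le h^2$. By \eqref{E:g} we have $|\sum_i\pm(\nu_i/b_i)g_{k_i}^*|\le4y^*$ for all signs, and hence $\bar N_2^*(a')\le4/h$. Now \eqref{E:three} yields
$$\sum_{i\in Q}\nu_i\le\frac{4\Lambda}h\max(t,h^2)\le\frac14\max(t,h^2).$$
Together with \eqref{E:mass}, this shows that $t\le\max(h^2,8C_1+2)$.
\end{proof}

This completes the proofs of Theorems \ref{T:1} and \ref{T:2}. For Theorem~\ref{T:3} we need the following results.

\begin{thmC}
Let $(e_i)$ be a basis of a Banach space.
\begin{enumerate}
\item[i)] {\rm\cite[Theorem 3.4]{AW}} If $(e_i)$ is $1$-greedy, then all coordinate projections have norm at most one, and $\|\one_A\|$ depends only on $|A|$.
\item[ii)] {\rm\cite{MA}} If $(e_i)$ is unconditional and bidemocratic, then it is $1$-greedy for some equivalent norm.
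\end{enumerate}
\end{thmC}

\begin{proof}[Proof of Theorem \ref{T:3}]
Sufficiency is Theorem~C(ii). Since bidemocracy is unaffected by renorming, it remains to show that a $1$-greedy basis is bidemocratic. Let $\|x\|\le1/2$. By Theorem~C(i), the vector $|x|$ has norm at most $1$. Put $s_n=\tilde x_1+\dots+\tilde x_n$ and $w_n=\varphi(n)-\varphi(n-1)\ge0$, where $\varphi(0)=0$.

Let $A$ be the set of indices of $n$ largest coefficients of $|x|$. By Theorem~C(i) there is a norm one functional $f$, supported on $A$, with $f(\one_A)=\varphi(n)$. For $i\in A$ we have $f(\one_{A\setminus\{i\}})\le\varphi(n-1)$, and hence $f(e_i)\ge w_n$. Evaluating $f$ at $|x|$ gives
$$w_ns_n\le1\quad\text{and}\quad\varphi(n)\tilde x_n\le1.$$
We prove by induction that $s_n\le2n/\varphi(n)$. If $w_n\ge\varphi(n)/(2n)$, as is the case for $n=1$, this follows from the first inequality. Otherwise $\varphi(n-1)>\frac{2n-1}{2n}\varphi(n)$, and the second inequality gives
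$$s_n\le\frac{2(n-1)}{\varphi(n-1)}+\frac1{\varphi(n)}\le\frac1{\varphi(n)}\Big(\frac{4n(n-1)}{2n-1}+1\Big)\le\frac{2n}{\varphi(n)}.$$
Taking the supremum over $x$, we obtain $\varphi(n)\varphi^*(n)\le4n$.
\end{proof}

\end{document}
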